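\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\red}{{\rm red}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem*{condition}{Condition (B)}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

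\begin{document}
\title[Quasi-Projectivity and the Stability Threshold]
{Quasi-Projectivity of Moduli Spaces\\ up to the Stability Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Polarized varieties $(X,L)$ with canonical singularities, uniruled or
not, have a separated moduli scheme with quasi-projective reduction as
soon as $K_X+\delta(X,L)L$ is big, where $\delta$ is the stability
threshold. In every dimension at least three this fails, even for
manifolds, if big is weakened to pseudo-effective.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Moduli spaces of polarized varieties are quotients of parameter schemes
by projective linear groups. If the action is proper, the quotient is a
separated algebraic space (\cite{kem,ko97}), and one would like to know
when it carries an ample line bundle. E.~Viehweg (\cite{v}) proved that
it does for manifolds with semi-ample canonical bundle. G.~Schumacher
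and H.~Tsuji (\cite[Theorem~1]{st}) stated that properness alone is
enough. J.~Koll\'ar (\cite{ko06}) gave counterexamples consisting of
rational manifolds, and \cite{st} was later retracted. Koll\'ar left
open the case of non-uniruled manifolds whose canonical bundle is not
nef. For uniruled varieties, the principal positive result concerns
K-stable Fano varieties with the anticanonical polarization
(\cite{cp,xz,lxz}). M.~Hattori (\cite{hat}) proved the ampleness of the
CM line bundle on proper families of maximal variation of specially
K-stable varieties. His hypothesis is that $K_X+\delta(X,L)L$ is ample,
together with a J-stability condition.

In this paper the hypothesis of \cite{st} is replaced by one numerical
inequality. It covers all non-uniruled manifolds, all K-stable Fano
manifolds and many other uniruled ones. We also show that it cannot be
relaxed to the corresponding weak inequality.

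We work over $\mathbb C$. As in \cite{ko06}, a polarization of a normal
projective variety $X$ is the isomorphism class of an ample line bundle
$L$. In a flat family it is a section of the relative Picard functor.
By a {\em class} $\cK$ we mean a locally closed substack of finite type
of the stack of polarized varieties. Thus a class corresponds to an
invariant locally closed part of a Hilbert scheme, see
Section~\ref{proofmain}. For $X$ with canonical singularities we compare
the Fujita invariant
$$
a(X,L)=\inf\{t\in\mathbb R;\ K_X+tL \text{ is big}\}
$$
with the stability threshold $\delta(X,L)>0$ of \cite{fo,bj}, which is
recalled in Section~\ref{thresholds}.

\begin{theorem}\label{main}
Let $\cK$ be a class of polarized varieties with canonical
singularities, all of which satisfy
\begin{equation}\label{ineq}
a(X,L)<\delta(X,L).
\end{equation}
\begin{enumerate}
\item[(i)] The stack $\cK$ is separated and Deligne--Mumford, its moduli
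space $\cM$ is a separated scheme, and $\cM_\red$ is quasi-projective.
\item[(ii)] Suppose that the members are smooth, and that there is a
number $c_0$ such that $c_0<\delta(X,L)$ and $K_X+c_0L$ is nef for all
of them. Then $\cM$ itself is quasi-projective.
\end{enumerate}
\end{theorem}

Properness of the action is part of the conclusion. Condition
(\ref{ineq}) is open, so by Matsusaka's big theorem the polarized
manifolds with a given Hilbert polynomial that satisfy it form an open
class.

If $X$ is not uniruled, then $a(X,L)\le 0$ by \cite{bdpp}, and
(\ref{ineq}) holds for every $L$. If $X$ is Fano and $L=-K_X$, it reads
$\delta>1$, which is K-stability (\cite{bj,lxz}). Part (ii) contains
Viehweg's theorem for manifolds ($c_0=0$) and the case of K-stable Fano
manifolds ($c_0=1$). The product formula of \cite{zh} gives simple mixed
examples: the product of a K-stable Fano manifold, polarized by a high
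anticanonical power, with any non-uniruled polarized manifold.

It is even enough to have the inequality on one birational model. For
rational $t>\max(a(X,L),0)$ the {\em adjoint model}
$$
X_t=\Proj\bigoplus_k H^0(X,k(K_X+tL))
$$
exists by \cite{bchm}. Let $P_t$ be its tautological ample $\QQ$-line
bundle.

\begin{theorem}\label{adjoint}
Let $\cK$ be a class of polarized varieties with canonical
singularities and let $t>0$ be rational. Suppose that for every member
$K_X+tL$ is big, $X_t$ has canonical singularities, and
$a(X_t,P_t)<\delta(X_t,P_t)$. Then the conclusions of
Theorem~\ref{main}\,(i) hold.
\end{theorem}

For example, let $\pi:X\to Y$ be the blow-up of any submanifold of
codimension at least two in a K-stable Fano manifold, with exceptional
divisor $E$. If $L=-k\pi^*K_Y-E$ is ample and $k\ge3$, then $X_{1/2}=Y$
and the theorem applies. Koll\'ar's versal counterexamples, by contrast,
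are modifications of projective space, for which $a=\delta$.

\begin{theorem}\label{sharp}
For every $n\ge3$ there is an open class of polarized manifolds of
dimension $n$ with $a(X,L)\le\delta(X,L)$ which is a separated
Deligne--Mumford stack, but whose reduced moduli space is not a scheme.
\end{theorem}

We do not decide whether $\cM$ with its nilpotent structure is
quasi-projective without the additional assumption in
Theorem~\ref{main}\,(ii). Remark~\ref{nilp} identifies what is missing.

Theorem~\ref{main} is proved in two steps. In the first we divide the
parameter scheme only by a maximal torus. A point of this quotient is a
variety together with the divisor cut out by the coordinate simplex.
Inequality (\ref{ineq}) lets us weight this divisor so that the pair is
both klt and of log general type. The log canonical model of the pair
may contract part of the variety, but its boundary still determines the
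coordinate functions up to scalars and finitely many choices. So the
torus quotient is quasi-finite over the projective moduli space of
stable pairs.

In the second step the Hilbert--Mumford criterion turns torus invariants
into invariants of the whole group.

Adding a divisor in order to reach stable pairs is an established device
(\cite{al,kx}). C.~Birkar (\cite{bi}) uses canonically chosen divisors
to map certain moduli spaces of polarized minimal models quasi-finitely
to projective ones. Here no divisor is singled out, and all coordinate
simplices are used at once. The use of $\delta$ for positivity in
families goes back to G.~Codogni and Zs.~Patakfalvi (\cite{cp}), and our
ample line bundle has the form found by Viehweg.

\section{Stability thresholds and divisors of basis type}
\label{thresholds}
Let $(X,L)$ be a polarized klt variety of dimension $n$. For a prime
divisor $E$ over $X$ let $A_X(E)$ be its log discrepancy.

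\begin{definition}
The stability threshold is
$$
\delta(X,L)=\inf_E\frac{A_X(E)}{S_L(E)},\qquad\text{where}\quad
S_L(E)=\frac1{L^n}\int_0^\infty\vol(L-xE)\,dx .
$$
A divisor of $m$-basis type is a $\QQ$-divisor
$\frac1{mN}\sum_{i=1}^N{\rm div}(s_i)$, where $s_1,\dots,s_N$ is a basis
of $H^0(X,mL)$.
\end{definition}

By \cite{bj} we have $\delta(X,L)>0$. If $D_m$ is the divisor of
$m$-basis type of a basis compatible with the filtration by $\ord_E$,
then $\ord_E(D_m)\to S_L(E)$. Replacing $L$ by $kL$ divides both $a$ and
$\delta$ by $k$.

We need an estimate of Blum and Jonsson with a constant that is uniform
in families. The proof follows their use of Okounkov bodies.

\begin{lemma}\label{estimate}
Let $L$ be very ample, $D$ a divisor of $m$-basis type, and $E$ a prime
divisor over $X$. Then
$$
\ord_E(D)\le\frac{(m+n)^{n+1}\,L^n}{n!\;m\;h^0(X,mL)}\;S_L(E).
$$
\end{lemma}

\begin{proof}
Choose sections $x_0,\dots,x_n$ of $L$ such that the $x_i/x_0$, $i\ge1$,
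are local coordinates at a smooth point. For $0\ne s\in H^0(X,mL)$ let
$\nu(s)\in\mathbb N^n$ be the lexicographically smallest exponent in the
expansion of $s/x_0^m$. The Okounkov body $\Omega$ is the closure of the
set of all $\nu(s)/m$. It is convex of volume $L^n/n!$. It contains $0$
and the unit vectors, hence the cube $[0,1/n]^n$. The concave transform
of $\ord_E$ (\cite{bc}, \cite[\S2]{bj}) is a concave function $u\ge0$ on
$\Omega$ with mean value $S_L(E)$ and $u(\nu(s)/m)\ge\ord_E(s)/m$.

Let $s_1,\dots,s_N$ be the basis defining $D$. Suppose that
$\nu(s_i)=\nu(s_j)$ with $i\ne j$ and $\ord_E(s_i)\le\ord_E(s_j)$.
Subtracting a multiple of $s_j$ from $s_i$ increases $\nu(s_i)$ without
decreasing $\ord_E(s_i)$. This process stops, so we may assume that the
$\nu(s_i)$ are distinct. Then the cubes
$$
\frac{\nu(s_i)+[0,1]^n}{m+n}
=\frac m{m+n}\cdot\frac{\nu(s_i)}m+\frac n{m+n}\cdot[0,1/n]^n
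$$
lie in $\Omega$ and have disjoint interiors. By concavity
$u\ge\ord_E(s_i)/(m+n)$ on the $i$-th cube. Therefore
$$
\frac{L^n}{n!}\,S_L(E)=\int_\Omega u\ \ge\
\frac1{(m+n)^{n+1}}\sum_i\ord_E(s_i).
$$
\end{proof}

\begin{corollary}\label{klt}
Let $0<c<c'$, and let $\cK$ be a class of polarized klt varieties with
$\delta\ge c'$. If $m$ is sufficiently large and divisible, then
$(X,cD)$ is klt for every member of $\cK$ and every divisor $D$ of
$m$-basis type.
\end{corollary}

\begin{proof}
A fixed power of $L$ is very ample for all members, and only finitely
many Hilbert polynomials occur. Apply Lemma~\ref{estimate} to this
power. The constant tends to $1$ uniformly on $\cK$, so it is eventually
less than $c'/c$. Then $c\ord_E(D)<c'S_L(E)\le A_X(E)$ for all $E$.
\end{proof}

\section{Adjoint models in families}\label{families}
In this section $\cH$ is a connected reduced scheme of finite type,
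$f:\cX\to\cH$ is a flat projective family of varieties with canonical
singularities, and $\cL$ is an $f$-ample line bundle. The fibers $X_h$
are Gorenstein in codimension two. Hence some reflexive power
$\omega^{[r]}_{\cX/\cH}$ is invertible and commutes with base change
(\cite[Theorem~3.1]{ko23}). Given a rational number $c>0$, we take $r$
with $rc\in\mathbb Z$ and put
$$
\cN=\omega^{[r]}_{\cX/\cH}\otimes\cL^{rc}.
$$

The next lemma is a form of the invariance of plurigenera. Its proof is
that of de Fernex and Hacon (\cite[\S4]{dfh}). We include it because our
fibers need not be $\QQ$-factorial.

\begin{lemma}\label{pluri}
For all $k\ge1$ the sheaf $f_*\cN^k$ is locally free and commutes with
base change.
\end{lemma}

\begin{proof}
By Grauert's theorem it is enough to show that $h^0(X_h,\cN^k)$ is
constant. This can be checked on curves. So let $\cH$ be a smooth affine
curve and $0\in\cH$. Put $D=K_\cX+c\cL$. We have to extend a given
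section $s\ne0$ of $krD|_{X_0}$ to $\cX$.

By inversion of adjunction $(\cX,X_0+\Delta)$ is plt for a general
effective $\Delta\sim_\QQ c\cL$ with small coefficients. Pass to a small
$\QQ$-factorialization of $\cX$. Its special fiber is normal and crepant
over $X_0$, so it has canonical singularities, and the spaces of sections
do not change. Run the $(K_\cX+\Delta)$-minimal model program over $\cH$
with scaling of a large multiple of $\cL$. It terminates with some
$\cX'$, because $\Delta$ is big (\cite{bchm}). The special fiber is
numerically trivial over $\cH$. It is therefore never contracted, the
pair stays plt, and the special fiber stays normal.

Each contracted ray is negative for $K+c\cL$ and trivial for $K+t\cL$
with some $t>c$. So it is $K$-negative. By adjunction and the negativity
lemma (cf.\ \cite[Lemma~3.38]{km}), a step does not decrease the
discrepancies of the special fiber, and it strictly increases those of
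divisors lying over the locus where it is not an isomorphism. Thus the
special fiber stays canonical. Moreover, no prime divisor of the new
special fiber lies in that locus, since it would have had negative
discrepancy before. It follows that $\cX'\dashrightarrow\cX$ is an
isomorphism at all points of codimension at most one of $X'_0$.

Let $D'$ be the transform of $D$. The sheaf $\cO_{\cX'}(krD')$ is
Cohen--Macaulay (\cite[Corollary~5.25]{km}), so its restriction to
$X'_0$ is $S_2$. Hence $s$ defines a non-zero section of this
restriction. In particular $X'_0$ is not covered by $D'$-negative
curves. So $\cX'$ is not a Mori fiber space, and $D'$ is nef over $\cH$.
The boundary is big, so Kawamata--Viehweg vanishing gives
$H^1(\cX',krD'-X'_0)=0$. Therefore $s$ lifts to
$H^0(\cX',krD')=H^0(\cX,krD)$.
\end{proof}

\begin{corollary}\label{open}
The condition of having canonical singularities and satisfying
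(\ref{ineq}) is open in flat families of polarized varieties. If it
holds on a connected class, there are rational numbers $0<c<c'$ with
$a(X,L)<c<c'<\delta(X,L)$ for all members.
\end{corollary}

\begin{proof}
Having canonical singularities is an open condition by \cite{ka}. By
Lemma~\ref{pluri} the function $a^+=\max(a,0)$ is locally constant. The
function $\delta$ is lower semicontinuous in polarized $\QQ$-Gorenstein
families of klt varieties over a normal base (\cite[Theorem~B]{bl}), and
hence over a reduced base by normalization. As $\delta>0$, the first
claim follows. On a connected class $a^+$ is constant, and the open sets
$\{\delta>c'\}$ with rational $c'>a^+$ form a nested covering. One of
them is the whole class. Choose $c$ between $a^+$ and $c'$.
\end{proof}

\begin{proposition}\label{models}
Suppose that $K_{X_h}+c\cL_h$ is big for all $h$. For sufficiently
divisible $r$ the following holds for
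$$
g:\cY=\Proj_\cH\bigoplus_{k\ge0}f_*\cN^k\longrightarrow\cH .
$$
\begin{enumerate}
\item[(i)] The morphism $g$ is flat and projective, and its fibers $Y_h$
are the adjoint models $(X_h)_c$. The sheaf $\cO_\cY(1)$ is invertible
and $g$-ample, and $g_*\cO_\cY(k)=f_*\cN^k$ for $k\gg0$.
\item[(ii)] There is an open set $U\subset\cX$, smooth over $\cH$, on
which $\cX\dashrightarrow\cY$ is an open immersion. Its complement in
$\cY$ has codimension at least two in every fiber, and
$\cO_\cY(1)|_U=\cN|_U$.
\end{enumerate}
These data are equivariant for any algebraic group acting on
$(\cX\to\cH,\cL)$.
\end{proposition}

\begin{proof}
Stratify $\cH$ by finitely many smooth affine varieties. Over each
stratum the total space is klt, and $c\cL$ is $\QQ$-linearly equivalent
to a klt boundary. By \cite{bchm} and Lemma~\ref{pluri}, the restriction
of our algebra to each stratum is finitely generated. After replacing
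$r$ by a multiple, the algebra is generated in degree one on every
fiber, hence on $\cH$. Together with Lemma~\ref{pluri} this gives (i).

Let $\varphi$ be the morphism to $\cY$ defined on the open set where
$f^*f_*\cN\to\cN$ is surjective. There $\varphi^*\cO_\cY(1)=\cN$. Let
$U$ be the part where $f$ is smooth and $\varphi$ is quasi-finite. The
map $U_h\to Y_h$ is birational and quasi-finite with normal target, so
it is an open immersion. Since $U$ is flat over $\cH$, also $\varphi|_U$
is an open immersion.

The variety $Y_h$ is the log canonical model of any klt pair
$(X_h,\Delta)$ with $\Delta\sim_\QQ c\cL_h$. Thus
$X_h\dashrightarrow Y_h$ extracts no divisor, and it contracts all fixed
components of $|\cN_h|$. So every point of codimension one of $Y_h$ lies
in $U_h$. Equivariance holds because the construction commutes with base
change.
\end{proof}

\section{Moduli spaces of stable pairs}\label{pairs}
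Fix a dimension, a volume, and a rational number $0<\gamma\le1$. A {\em
stable family} over a reduced scheme $S$ is a flat projective morphism
$g:Y\to S$ with an effective relative Mumford divisor $B$, such that
$K_{Y/S}+\gamma B$ is $\QQ$-Cartier and $g$-ample and all fibers
$(Y_s,\gamma B_s)$ are semi-log canonical. If the fibers are normal, a
relative Mumford divisor is the closure of a relative Cartier divisor on
an open set which is smooth over $S$ and whose complement has
codimension at least two in each fiber. We use two facts.

\begin{enumerate}
\item[(S1)] Stable families with the fixed invariants over reduced bases
are classified by a proper Deligne--Mumford stack with a projective
coarse moduli space $\cS$ (\cite[Theorems~4.1 and~8.2]{ko23},
\cite{kp}). In particular, an isomorphism between the generic fibers of
two stable families over a discrete valuation ring extends to the
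families.
\item[(S2)] For $k$ sufficiently large and divisible, a power of
$$\det g_*\cO_Y(k(K_{Y/S}+\gamma B))$$
is, functorially in the family, the pull-back of an ample line bundle on
$\cS_\red$.
\end{enumerate}

Fact (S2) follows from \cite[Theorem~1.2]{px}, applied to a finite cover
of the stack by a normal projective scheme. That theorem gives the
ampleness of the CM class, which is the leading coefficient in the
Knudsen--Mumford expansion of these determinants.

\section{A stability criterion}\label{crit}
Let $G=SL_N$ act on $\PP_{N-1}$ with coordinates $x_1,\dots,x_N$, and let
$T\subset G$ be the diagonal torus. Let $\cH$ be a connected, reduced,
separated $G$-scheme of finite type with an equivariant quasi-finite
morphism to the Hilbert scheme of $\PP_{N-1}$. Denote by $f:\cX\to\cH$
the induced family, and put $\cL=\cO_\cX(1)$ and
$D=\{x_1\cdots x_N=0\}\subset\cX$.

\begin{condition}
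There is a rational number $c>0$ such that for all closed points
$h\in\cH$
\begin{enumerate}
\item[(i)] $X_h$ is a variety with canonical singularities which lies in
no hyperplane,
\item[(ii)] $K_{X_h}+c\cL_h$ is big,
\item[(iii)] the pair $(X_h,\frac cN D_h)$ is klt.
\end{enumerate}
\end{condition}

By Lemma~\ref{pluri}, for sufficiently divisible $k$ we have a
$G$-linearized line bundle
$$
\Lambda=\det f_*\big(\omega^{[k]}_{\cX/\cH}\otimes\cL^{kc}\big).
$$
For a section $s$ of a positive power of $\Lambda$ we write
$\cH_s=\{s\ne0\}$.

\begin{theorem}\label{criterion}
Assume Condition (B), and let $k$ be sufficiently large and divisible.
Then all stabilizers in $G$ are finite, and $\cH$ is covered by affine
open sets $\cH_s$ with $s$ invariant under $G$.
\end{theorem}

In other words, every point is properly stable in the sense of Mumford.
Hence the action is proper, the geometric quotient $\cH/G$ is
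quasi-projective, and a power of $\Lambda$ descends to an ample line
bundle on it (\cite[Theorem~1.10 and Corollary~2.5]{git}).

\section{The quotient by the maximal torus}

\begin{proposition}\label{torus}
Under the assumptions of Theorem~\ref{criterion} the action of $T$ is
proper, and $\cH$ is covered by affine open sets $\cH_s$ with $s$
invariant under $T$.
\end{proposition}

\begin{proof}
Take $g:\cY\to\cH$ and $U$ from Proposition~\ref{models}. Put
$\gamma=c/N$, and let $B$ be the closure of $D\cap U$ in $\cY$. We may
assume that $r\gamma$ is an integer. The section
$(x_1\cdots x_N)^{r\gamma}$ gives an isomorphism
\begin{equation}\label{iso}
\cO_\cY(r(K_{\cY/\cH}+\gamma B))\simeq\cO_\cY(1)
\end{equation}
on $U$. It extends to $\cY$, because the fibers are normal and the
complement of $U$ has codimension at least two in each of them. The
fiber $(Y_h,\gamma B_h)$ is the log canonical model of the klt pair
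$(X_h,\gamma D_h)$, so it is klt. Thus $(\cY,\gamma B)\to\cH$ is a
stable family.

The monomial $x_1\cdots x_N$ is invariant under $T$. Hence the family
and the isomorphism (\ref{iso}) are $T$-equivariant. By (S1) we get a
$T$-invariant morphism $\Phi:\cH\to\cS_\red$. By (S2) and
Proposition~\ref{models}\,(i), a power of $\Lambda$ is isomorphic, as a
$T$-linearized bundle, to the pull-back of an ample line bundle.

We show that $T$ acts properly. Let $R$ be a discrete valuation ring
with fraction field $K$. Let $h_1,h_2\in\cH(R)$ and
$\tau={\rm diag}(\tau_1,\dots,\tau_N)\in T(K)$ satisfy $\tau h_1=h_2$.
Then $\tau$ induces an isomorphism between the generic fibers of the two
stable families over $R$. By (S1) it extends over $R$, so it identifies
the local rings at the generic points of the special fibers. These
points lie in the pull-backs of $U$. As no fiber of $f$ lies in a
hyperplane, $x_i/x_j$ is a unit in both local rings. The isomorphism
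multiplies this function by $\tau_i/\tau_j$, which is therefore a unit of
$R$. Since $\prod\tau_i=1$, we get $\tau\in T(R)$. As $\cH$ is
separated, this verifies the valuative criterion.

Next we show that each fiber of $\Phi$ is a finite union of $T$-orbits.
Fix a stable pair $(Y_0,\gamma B_0)$, and suppose that an isomorphism
$(Y_h,B_h)\simeq(Y_0,B_0)$ is given. It turns $x_i/x_1$ into a rational
function $\phi_i$ on $Y_0$ with
$$
-B_0\le{\rm div}(\phi_i)\le B_0 .
$$
There are finitely many such divisors, and each determines $\phi_i$ up
to a constant factor. Now $X_h$ is the closure of the image of
$(\phi_1:\dots:\phi_N)$. So up to the action of $T$ there are finitely
many possibilities for $X_h\subset\PP_{N-1}$, and hence for $h$.

Since the action is proper, the geometric quotient $Q=\cH/T$ exists as a
separated algebraic space of finite type, and $\cH\to Q$ is affine
(\cite{kem,ko97}). The induced map $Q\to\cS_\red$ is quasi-finite and
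separated, hence quasi-affine by Zariski's main theorem. Thus $Q$ is a
scheme, and the ample bundle of (S2) pulls back to an ample bundle on
$Q$. Cover $Q$ by affine non-vanishing loci of sections of its powers,
and pull these sections back to $\cH$.
\end{proof}

\section{Proof of the stability criterion}
The passage from a maximal torus to the whole group is known in great
generality for normal varieties, see Hausen \cite{hau} and the
references there. We need the following version without normality.

\begin{lemma}\label{hm}
Let a connected reductive group $G$ with maximal torus $T$ act on a
separated scheme $\cH$ of finite type, and let $\Lambda$ be a
$G$-linearized line bundle. If $\cH$ is covered by affine sets $\cH_s$
with $s$ invariant under $T$, then it is covered by affine sets $\cH_s$
with $s$ invariant under $G$.
\end{lemma}

\begin{proof}
Choose a finite affine covering $\cH_{s_1},\dots,\cH_{s_p}$ with
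$T$-invariant $s_i$. After taking powers we may assume that all $s_i$
are sections of the same $\Lambda^j$, and that $\cO(\cH_{s_i})$ is
generated by finitely many fractions $u/s_i$ with
$u\in H^0(\cH,\Lambda^j)$. Let $V\subset H^0(\cH,\Lambda^j)$ be a finite
dimensional $G$-submodule containing all these sections. Let
$W\subset V$ be the span of the translates $\sigma s_i$, $\sigma\in G$.

The equivariant morphism $\cH\to P=\Proj\Sym V$ is a closed immersion
over each set $\{s_i\ne0\}$, hence over each $\{\sigma s_i\ne0\}$. So
$\cH$ is a closed subscheme of the complement $P^\circ$ of the common
zero locus of $W$.

Let $h\in\cH$ be a closed point, and let $w\in W^\vee$ be evaluation at
$h$, for some trivialization of the fiber of $\Lambda$. Any
one-parameter subgroup $\mu$ of $G$ lies in some $\sigma T\sigma^{-1}$,
and then it fixes all $\sigma s_i$. These sections have no common zero,
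so one of them is non-zero at $h$. Therefore $\mu(z)w$ does not tend to
$0$ as $z\to0$. By the Hilbert--Mumford criterion there is a
$G$-invariant $s\in\Sym^dW$ with $d>0$ and $s(w)\ne0$. The set
$\{s\ne0\}\subset P$ is affine and contained in $P^\circ$. Its closed
subscheme $\cH_s$ is an affine neighborhood of $h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
The covering exists by Proposition~\ref{torus} and Lemma~\ref{hm}.
Suppose that some point of an invariant affine set $\cH_s$ has infinite
stabilizer. The closure of its orbit in $\cH_s$ contains a closed orbit
of dimension less than $\dim G$. By Matsushima's theorem the stabilizers
on this orbit are reductive, so they contain one-dimensional tori. Some
point of the orbit is then fixed by a one-dimensional subtorus of $T$.
This contradicts the properness of the action of $T$.
\end{proof}

\section{The moduli scheme and its non-reduced structure}
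\label{proofmain}
Let $\cK$ be a connected class. Take $m$ such that $mL$ is very ample
without higher cohomology for all members, and put $N=h^0(X,mL)$. Let
$\cH$ parameterize the members together with a basis of $H^0(X,mL)$ up to
a common scalar. Then $\cK=[\cH/PGL_N]$. A point of $\cH$ is an embedded
variety with an $m$-th root of $\cO(1)$, so $\cH$ is a locally closed
subscheme of a relative Picard scheme over the Hilbert scheme. It is
connected, separated, of finite type, and quasi-finite over the Hilbert
scheme.

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $\cK$ is connected. Choose $c<c'$ by
Corollary~\ref{open}, and then $m$ by Corollary~\ref{klt}. For
$h\in\cH$ the divisor $\frac1{mN}D_h$ is of $m$-basis type. So
$\cH_\red$ satisfies Condition (B) with the constant $c/m$.

By Theorem~\ref{criterion}, $G$ acts properly on $\cH_\red$ with
quasi-projective quotient, and $\cH_\red$ is covered by invariant affine
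open sets. Properness and affineness depend only on the reduced
structure. Hence $\cK$ is a separated Deligne--Mumford stack, and $\cH$
is covered by invariant affine open sets. The spectra of their rings of
invariants glue to the separated scheme $\cM$. Taking invariants is
exact, so $\cM_\red=\cH_\red/G$. This proves (i).

In case (ii), the covering argument of Corollary~\ref{open} allows us to
take $c>c_0$. Then $K_X+cL$ is ample for all members. By Serre vanishing,
for large divisible $k$ the direct image defining $\Lambda$ is locally
free and commutes with base change over $\cH$ itself. So $\Lambda$
extends to a $G$-linearized line bundle on $\cH$. Stability for such a
bundle can be checked on $\cH_\red$ (\cite[Proposition~1.16]{git}).
Hence $\cM=\cH/G$ is quasi-projective.
\end{proof}

\begin{remark}\label{nilp}
On the reduced base of a family $(f:X\to S,L)$, the ample sheaf obtained
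above is a positive rational power of
$$
\big(\det f_*(\omega^{[k]}_{X/S}\otimes L^{kc})\big)^{mN}\otimes
\big(\det f_*L^m\big)^{-kc\rho},
$$
where $\rho$ is the rank of the first direct image. The proof of (ii)
works whenever a power of $\Lambda$ extends equivariantly from $\cH_\red$
to $\cH$. Lemma~\ref{pluri} does not provide this, because Grauert's
theorem needs a reduced base.
\end{remark}

\section{Reduction to an adjoint model}

\begin{proof}[Proof of Theorem~\ref{adjoint}]
The conclusions depend only on the reduced structure, so let $\cK$ be
reduced and connected. By Proposition~\ref{models} the adjoint models
$X_t$ form a flat polarized family $\cY$ over $\cK$. By
Corollary~\ref{open} it defines a morphism $\cK\to\cK'$ to a reduced
class to which Theorem~\ref{main} applies.

Consider two families in $\cK$ over a discrete valuation ring and an
isomorphism of their generic fibers. The induced isomorphism of adjoint
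models extends, since $\cK'$ is separated. By
Proposition~\ref{models}\,(ii), the birational map between the two
original families is then an isomorphism in codimension one. It
preserves the polarizations, so it is an isomorphism (\cite{mm}). The
Isom schemes of polarized families are affine, and we have just seen
that they are proper. Thus $\cK$ is a separated Deligne--Mumford stack,
and $\cM$ exists as a separated algebraic space.

The fibers of $\cY$ have canonical singularities, so its relative
canonical class is $\QQ$-Cartier, as in Section~\ref{families}. On $U$ we
have $\cO_\cY(1)=\omega^r\otimes L^{rt}$ locally over the base, for a
sufficiently divisible $r$. Hence $L^m|_U$ extends to a line bundle on
$\cY$ for sufficiently divisible $m$. Form the parameter scheme $\cH$
with this $m$. The coordinates $x_1,\dots,x_N$ extend from $U$ to
sections of that line bundle. On the $N$-th fiber power of $\cY$ over
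$\cH$ consider
$$
\Gamma=\{(y_1,\dots,y_N);\ \det(x_i(y_j))=0\}.
$$
The $x_i$ are linearly independent on each fiber, so $\Gamma$ is a
relative Cartier divisor. It does not depend on the basis. Hence it
lifts $\cK\to\cK'$ to a morphism $\cK\to\mathcal Z$, where $\mathcal Z$
is a union of finitely many components of the relative Hilbert scheme of
the $N$-th power of the universal family over $\cK'$. The stack
$\mathcal Z$ is projective over $\cK'$. By Theorem~\ref{criterion} and
\cite[Proposition~2.18]{git}, its coarse moduli space $Z$ is
quasi-projective.

On a fiber, fixing general points $y_2,\dots,y_N$ in $\Gamma$ gives
divisors which span the linear system $\langle x_1,\dots,x_N\rangle$ on
$X_t$. The image of $X_t$ under this system is $X\subset\PP_{N-1}$. So
$(X_t,\Gamma)$ determines $(X,mL)$, and therefore $(X,L)$ up to finitely
many choices. Thus $\cM\to Z$ is quasi-finite and separated. By
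Zariski's main theorem $\cM$ is a quasi-projective scheme.
\end{proof}

\section{The borderline case}
We prove Theorem~\ref{sharp} by means of projective bundles over curves.
That the stack of vector bundles of rank at least three has open parts
with separated, non-schematic moduli spaces was discovered by Weissmann
and Zhang (\cite{wz}). We verify this directly for the open part that we
need, and we estimate the thresholds.

Fix $n\ge3$ and a genus $g\ge2$.

\begin{definition}
A vector bundle $\cE$ of rank $n$ and degree $0$ on a smooth projective
curve $C$ of genus $g$ is called admissible if it is semistable and all
its non-zero proper subbundles of degree $0$ have rank one.
\end{definition}

Let $\cK$ consist of the manifolds $\pi:X=\PP(\cE)\to C$, where $C$ is
any such curve and $\cE$ is admissible, with any polarization
$$
L\equiv-K_{X/C}+F\equiv n\xi+F .
$$
Here $F$ is a fiber and $\xi=c_1(\cO_X(1))$. A small deformation of $X$
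is the projectivization of a deformation of $\cE$ over a deformation of
$C$. Admissibility is an open condition, by the properness of Quot
schemes. So $\cK$ is open, and it is of finite type by Matsusaka's
theorem.

\begin{lemma}\label{threshold}
Every member of $\cK$ satisfies $a(X,L)=1\le\delta(X,L)$.
\end{lemma}

\begin{proof}
As $\cE$ is semistable of degree $0$, both the nef and the
pseudo-effective cone are spanned by $\xi$ and $F$ (\cite{mi}). From
$K_X+tL\equiv n(t-1)\xi+(2g-2+t)F$ we get $a(X,L)=1$.

For $\delta$ we use the method of Abban and Zhuang (\cite{az}). Let
$0<c<1$, let $E$ be a prime divisor over $X$, and let $F$ be a fiber
meeting its center. Choose a basis of $H^0(X,mL)$ compatible with the two
filtrations given by $\ord_E$ and $\ord_F$. Write its divisor of basis
type as $D=bF+D'$, with $F$ not in the support of $D'$.

The bundle $\pi_*\cO_X(mL-jF)$ is semistable of slope $m-j$. So it has no
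sections for $j>m$, and for $j\le m-2g$ the restriction
$H^0(X,mL-jF)\to H^0(F,-mK_F)$ is surjective. With $\rho=h^0(F,-mK_F)$ we
have $h^0(X,mL)=\rho(m+1-g)$ for large $m$. At most $\rho$ basis elements
have a given order along $F$. It follows that $b\le1$ for large $m$, and
that
$$
D'|_F=\frac1{m+1-g}\sum_{j=0}^{m-2g}D_j+R .
$$
Here the $D_j$ are divisors of $m$-basis type for $-K_F$, and $R$ is
effective of degree $O(1/m)$.

We have $F\simeq\PP_{n-1}$ and $\delta(F,-K_F)=1$. For a prime divisor
$E'$ over $F$, Lemma~\ref{estimate} therefore gives
$\ord_{E'}(D_j)\le(1+o(1))A_F(E')$, uniformly in $E'$ and $j$. Also
$\ord_{E'}(R)\le\deg(R)A_F(E')$. Hence $(F,cD'|_F)$ is klt for large $m$.
By inversion of adjunction $(X,F+cD')$ is plt near $F$, so
$A_X(E)\ge c\ord_E(D)$. Letting $m\to\infty$ and then $c\to1$ gives
$A_X(E)\ge S_L(E)$.
\end{proof}

\begin{lemma}\label{separated}
The stack $\cK$ is separated and Deligne--Mumford.
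\end{lemma}

\begin{proof}
A non-zero homomorphism between admissible bundles is an isomorphism.
Indeed, by semistability its kernel and image are subbundles of degree
$0$. So the kernel has rank $0$ or $1$, and the image has rank $1$ or
$n$. Since $n\ge3$, the kernel is zero.

Now take two families in $\cK$ over a complete discrete valuation ring
with algebraically closed residue field. They have the form
$\PP(\cE_1)$ and $\PP(\cE_2)$. An isomorphism of the generic fibers
induces one of the base curves, which extends because $g\ge2$. After
twisting $\cE_2$ by a line bundle of relative degree $0$, the
isomorphism comes from an isomorphism between $\cE_1$ and $\cE_2$ on the
generic fiber. Multiplied by a suitable power of the uniformizer, this
extends to a homomorphism which is non-zero on the special fiber. It is
then an isomorphism. So the Isom schemes are proper and affine, hence
finite.
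\end{proof}

\begin{proposition}\label{noscheme}
The reduced moduli space $\cM_\red$ of $\cK$ is not a scheme.
\end{proposition}

\begin{proof}
Fix $C$ and a point $p\in C$. Admissible bundles are simple. Those with
trivial determinant have a smooth moduli space $V$ of pure dimension
$(n^2-1)(g-1)$, which is a separated algebraic space by the preceding
proof. The map $V\to\cM_\red$ given by
$\cE\mapsto(\PP(\cE),-K_{X/C}+\pi^*p)$ has finite fibers, because
${\rm Aut}(C)$ and the $n$-torsion of ${\rm Pic}(C)$ are finite. If
$\cM_\red$ were a scheme, then $V$ would be a scheme. Suppose that this
is so.

Let $\psi:V\to SU_C(n)$ be the natural morphism to the projective moduli
space of semistable bundles with trivial determinant. It is an
isomorphism over the stable locus. The admissible bundles in $V$ which
are not stable are exactly the non-split extensions
$$
0\to(\det\cF)^{-1}\to\cE\to\cF\to0
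$$
with $\cF$ stable of rank $n-1$ and degree $0$. To see that such an
extension is admissible, note that a proper subbundle of degree $0$ and
rank at least two would map isomorphically onto $\cF$ and split the
sequence.

The bundles $\cF$ depend on $(n-1)^2(g-1)+1$ parameters, and
$\Ext^1(\cF,(\det\cF)^{-1})$ has dimension $(n-1)(g-1)\ge2$. So the
non-stable locus has dimension at most $n(n-1)(g-1)$, and its codimension
in $V$ is at least $(n-1)(g-1)\ge2$. The variety $SU_C(n)$ is locally
factorial (\cite{dn}). Hence every line bundle on $V$ is a pull-back
under $\psi$.

For fixed $\cF$, non-proportional extension classes give non-isomorphic
bundles, and all of them have the same image under $\psi$. So $V$
contains a complete irreducible curve $Z$ contracted by $\psi$. Every
line bundle on $V$ has degree $0$ on $Z$. On the other hand, $V$ is a
smooth separated variety, and the complement of an affine open set
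meeting $Z$ is a divisor which meets $Z$ without containing it. It has
positive degree on $Z$, a contradiction.
\end{proof}

Lemmas~\ref{threshold} and~\ref{separated} together with
Proposition~\ref{noscheme} prove Theorem~\ref{sharp}.

\end{document}
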